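# Schrödinger maps with Brownian data and frequency saturation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Schrödinger map equation has a global flow for almost every Brownian loop on the sphere, and that this flow preserves the Gibbs measure. It is the limit of a model in which the high frequencies of the effective field are saturated. The solution is unique among all solutions whose law is dominated by the Gibbs measure. We extend the flow to the line, and we identify the periodic flow with the scaling limit of the classical Heisenberg chain.

## 1. Introduction

We study the Schrödinger map equation, or continuum Heisenberg ferromagnet,
$$\partial_tS=S\times S_{xx}=\partial_x(S\times S_x),\qquad S(t,x)\in\mathbb S^2,\qquad S_{|t=0}=S_0,\tag{1.1}$$
with $x$ in $\mathbb T_L=\mathbb R/L\mathbb Z$, $L\ge1$, or in $\mathbb R$. Our purpose is to solve (1.1) at thermal equilibrium.

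Two features of (1.1) explain the difficulty.

- *Hamiltonian structure.* The energy is $E=\frac12\int|S_x|^2$. The formal Gibbs measure $e^{-\beta E}\prod_xdS(x)$ is the law $\nu$ of a Brownian loop on $\mathbb S^2$, or of a stationary Brownian path when $x\in\mathbb R$.
- *Scaling.* The symmetry $S\mapsto S(\lambda^2t,\lambda x)$ preserves the $\dot H^{1/2}$-norm. Brownian paths belong to $H^s_{\rm loc}$ only for $s<1/2$.

Smooth data give global solutions [8, 18], but an instability is already present at the critical regularity.

**Theorem 1.1** (From [13]). *For every $t>0$, the flow map of (1.1) on the circle is discontinuous from the smooth maps, endowed with the weak topology of $H^{1/2}$, to the distributions.*

The invariance of $\nu$ is the first of the two open problems discussed by Angelopoulos, Killip and Vişan [3], who solved its analogue for an integrable spin chain. The Hasimoto transform turns (1.1) into the focusing cubic Schrödinger equation and Brownian motion into white noise. White noise lies outside the well-posedness theories in $H^s(\mathbb R)$, $s>-1/2$ [12], and in Fourier–Lebesgue spaces [17]. The stationary solutions of (1.1) constructed in [11] have finite energy. Compactness arguments in the style of [1] can produce stationary weak solutions, but they give neither uniqueness nor a flow. For wave maps with Brownian data, see [4, 5]. To our knowledge, no flow has been constructed for (1.1) with such data.

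We prove three results, at every temperature. On the circle, (1.1) has a global flow which preserves $\nu$, and every solution whose law stays dominated by $\nu$ is given by this flow (Theorem 4.2). As $L\to\infty$, these flows converge to a flow on the line, which preserves the law of stationary Brownian motion (Theorem 5.1). Finally, the usual, non-integrable, Heisenberg chain converges to the periodic flow (Theorem A.1).

Our approximation is analogous to the frequency saturation of Carles [6]. There, the potential $|u|^2$ in the nonlinear Schrödinger equation is replaced by $\Pi(|u|^2)$, where $\Pi$ is a frequency cut-off. The new potential is real, so the mass is conserved, and it is bounded in terms of the mass. This gives a global flow in a rough space, and the cut-off is removed by estimating a source term. Here the field $S_{xx}$ plays the role of the potential, and the length $|S(x)|$ that of the mass.

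We choose the cut-off so that the saturated flows commute with (1.1). This is the method of commuting flows of Killip and Vişan [15], applied to white noise for KdV in [14]. The integrable structure that we use is classical [10]. Our uniqueness class is modelled on those of [2, 9], and the uniqueness proof uses a commutator argument in the spirit of [7].

We do not prove uniqueness on the line, or convergence of classical solutions with smoothed data. Nor do we claim the invariance of white noise for the cubic Schrödinger equation, which involves an additional phase.

### Notations

We fix $\beta>0$ and $\alpha\in(1/3,1/2)$. We set $X=C(\mathbb T_L;\mathbb R^3)$ and $\Sigma=C(\mathbb T_L;\mathbb S^2)$, and $B$ is the closed unit ball of $X$. Functions on $\mathbb T_L$ are also viewed as functions on $\mathbb R$. The products $\cdot$ and $\times$ are extended bilinearly to $\mathbb C^3$, and $\langle f,g\rangle=\int f\cdot g$.

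We denote by $\Pi_\varepsilon$, $0<\varepsilon\le1$, the convolution with $\varepsilon^{-1}\rho(\cdot/\varepsilon)$, where $\rho$ is a smooth even probability density supported in $[-1/8,1/8]$. Implicit constants may depend on $\alpha$, on $\beta$ and, unless stated otherwise, on $L$.

Let $\|f\|_*=\inf\{\|f_0\|_\infty+\|f_1\|_\infty:\ f=f_0+\partial_xf_1\}$. This norm controls the $H^{-1}$-norm. The identity
$$U\times U_x-V\times V_x=(U-V)\times(U+V)_x+\partial_x\big(V\times(U-V)\big)$$
gives
$$\|U\times U_x-V\times V_x\|_*\le\|U-V\|_\infty\big(\|V\|_\infty+\|U_x\|_\infty+\|V_x\|_\infty\big).\tag{1.2}$$

## 2. From Brownian loops to a globally well-posed model

### 2.1. The nonlinearity at fixed time

Let $p_x(a,b)$ be the kernel of $\exp(\frac{x}{2\beta}\Delta_{\mathbb S^2})$. The measure $\nu=\nu_L$ on $\Sigma$ is defined by its marginals. For $x_1<\dots<x_n<x_{n+1}=x_1+L$, the vector $(S(x_j))_{j\le n}$ has a density proportional to $\prod_jp_{x_{j+1}-x_j}(a_j,a_{j+1})$, where $a_{n+1}=a_1$.

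This measure is translation invariant. On $[0,1/2]$, it has a density with respect to the law of the stationary Brownian motion
$$dS=\beta^{-1/2}\,dW\times S-\beta^{-1}S\,dx .$$
The density depends only on $(S(0),S(1/2))$ and is bounded uniformly in $L$. Local moment bounds for Brownian motion therefore carry over to $\nu$, uniformly in $L$.

For Brownian motion, adapted $F$ and $2\le q<\infty$, Burkholder's inequality gives
$$\Big\|\int_0^{1/2}F\,dS\Big\|_{L^q}\lesssim\Big(\int_0^{1/2}\|F(x)\|_{L^q}^2dx\Big)^{1/2}.\tag{2.1}$$
The increments are sub-Gaussian, so chaining gives, uniformly in $L$,
$$\|S(x)-S(y)\|_{L^q(\nu)}\lesssim|x-y|^{1/2},\qquad\nu\big(\|S\|_{C^\alpha}>\lambda\big)\lesssim Le^{-c\lambda^2}.\tag{2.2}$$

We define the current $J=S\times S_x$ by
$$\langle\phi,J(S)\rangle=\lim\sum_j\phi(x_j)\cdot\big(S(x_j)\times S(x_{j+1})\big).\tag{2.3}$$
Here $\phi$ is smooth, and the limit is taken in $L^q(\nu)$ as the mesh of the partition tends to zero. Locally, this is the Itô integral $\int\phi\cdot(S\times dS)$. Hence
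$$\|\langle\phi,J\rangle\|_{L^q(\nu)}\lesssim\|\phi\|_{L^2},\tag{2.4}$$
with a constant depending on $L$ only through the length of the support of $\phi$. In particular $J\in L^2(\nu;H^{-1})$.

**Lemma 2.1.** *Let $K$ be an even Lipschitz probability density supported in $[-1/8,1/8]$, with $K(x)\lesssim\varepsilon^{-1}e^{-|x|/\varepsilon}$. Set $U=K*S$ and $r=K*J-U\times U_x$. Then*
$$\|r\|_{L^2(\nu;H^{-1/4})}\lesssim\varepsilon^{1/4},\qquad\|U\times U_x-J\|_{L^2(\nu;H^{-1})}\lesssim\varepsilon^{1/2}.$$
*For fixed $\phi\in C_c^\infty(\mathbb R)$, we have $\|\langle\phi,U\times U_x-J\rangle\|_{L^2(\nu)}\lesssim\varepsilon^{1/2}$, uniformly in $L$.*

*Proof.* Let $\mathcal K(x)=\int_{-\infty}^xK$ and $x\in[1/8,3/8]$. Then
$$U(x)=S(0)+\int_0^{1/2}\mathcal K(x-y)\,dS(y),\qquad U_x(x)=\int_0^{1/2}K(x-y)\,dS(y).$$
Apply Itô's product formula. The bracket term vanishes because the cross product is antisymmetric, and we obtain
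$$r(x)=\int_0^{1/2}\Big(\int_0^yk_x(y,z)\,dS(z)\Big)\times dS(y),$$
$$k_x(y,z)=K(x-y)\big(1-\mathcal K(x-z)\big)+\mathcal K(x-y)K(x-z).$$
For $z<y$, we have $|k_x(y,z)|\lesssim\varepsilon^{-1}e^{-(|x-y|+|x-z|)/2\varepsilon}$, hence $\int|k_x(y,z)|\,dx\lesssim e^{-|y-z|/4\varepsilon}$. Using (2.1) twice, and the stochastic Fubini theorem, we get
$$\|r(x)\|_{L^2(\nu)}\lesssim1,\qquad\Big\|\int_{1/8}^{3/8}\phi\cdot r\Big\|_{L^2(\nu)}\lesssim\varepsilon^{1/2}\|\phi\|_\infty .$$

By translation invariance, $\sum_n\mathbb E|\hat r(n)|^2\lesssim1$ and $\mathbb E|\hat r(n)|^2\lesssim\varepsilon$. Splitting at $|n|=1/\varepsilon$ gives the first estimate. We also get $\mathbb E\|r\|_{H^{-1}}^2\lesssim\varepsilon$. The other two estimates follow by applying (2.4) to $K*J-J$, since $|1-\hat K(n)|\lesssim\min(1,\varepsilon|n|)$ and $\|K*\phi-\phi\|_{L^2}\lesssim\varepsilon$. ∎

We write $r_\varepsilon$ for $r$ when $U=\Pi_\varepsilon S$. This function $U$ lies in $B$, but not in $\Sigma$. Since $1-|U(x)|^2=\int K(x-y)|S(y)-U(x)|^2dy$, we have
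$$\delta(U):=\big\|1-|U|^2\big\|_\infty\big(1+\|U_x\|_\infty\big)\lesssim\varepsilon^{3\alpha-1}\|S\|_{C^\alpha}^3.\tag{2.5}$$

We also need an integration by parts formula, of a type which is classical on loop groups [16].

**Lemma 2.2.** *Let $F\in C^1(X)$, with $F$ and $DF$ bounded on $B$, and let $\phi\in C^\infty(\mathbb T_L;\mathbb R^3)$. Then*
$$\int DF(S)[\phi\times S]\,d\nu=\beta\int F\,\langle\phi_x,J\rangle\,d\nu .$$

*Proof.* By a partition of unity, we may assume that $\phi$ is supported in $(0,1/2)$. Consider the rotations $R_\tau(x)=\exp(\tau\phi(x)\times)$, and write $(\partial_xR_\tau)R_\tau^{-1}=\omega_\tau\times$. Then $\omega_\tau=\tau\phi_x+O(\tau^2)$.

If $S$ is a Brownian motion, then $R_\tau S$ is a Brownian motion with drift $a\mapsto\omega_\tau\times a$. By Girsanov's theorem, its law has the density
$$\exp\Big(\beta\langle\omega_\tau,J\rangle-\frac\beta2\int|\omega_\tau\times S|^2\Big).$$
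The values at $0$ and $1/2$ are unchanged, so the same formula holds under $\nu$. We conclude by differentiating $\int F(R_\tau S)\,d\nu$ at $\tau=0$. ∎

### 2.2. Choice of the cut-off

The literal analogue of the model of [6] is
$$\partial_tS=S\times\frac{\partial_x^2}{1-h^2\partial_x^2}S=h^{-2}\,S\times(1-h^2\partial_x^2)^{-1}S.\tag{2.6}$$
It conserves $|S(x)|$, and its field is bounded in terms of $\|S\|_\infty$. It is therefore globally well-posed in $X$. However, it has no reason to preserve $\nu$. We replace $(1-h^2\partial_x^2)^{-1}S$ with a nonlinear cut-off which agrees with it to first order.

Let $\sigma_j$ be the Pauli matrices, and set $\hat a=\sum a_j\sigma_j$ for $a\in\mathbb C^3$. Thus $\hat a\hat b=a\cdot b+i\,\widehat{a\times b}$. For $S\in X$ and $0<h\le1$, solve $2h\Psi_x=\hat S\Psi$ with $\Psi(0)=\mathrm{Id}$, and set
$$M(x)=\Psi(x+L)\Psi(x)^{-1}=\tfrac12\big(\Delta+\hat m(x)\big),\qquad\Delta=\operatorname{tr}\Psi(L).$$
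The equation $2hM_x=[\hat S,M]$ and Duhamel's formula give
$$h\,m_x=iS\times m,\qquad\nabla\Delta=\frac m{2h},\tag{2.7}$$
where $\nabla$ is the $L^2$-gradient with respect to $S$. With $\Lambda=\exp(\frac L{2h}-\frac L{\sqrt h})$, define
$$G=\frac{\bar\Delta\,m}{|\Delta|^2+\Lambda^2},\qquad J_h=\frac1h\operatorname{Im}G,\qquad H_h=-\frac1h\log\big(|\Delta|^2+\Lambda^2\big).$$
The constant $\Lambda$ only serves to remove the singularity at $\Delta=0$. The saturated equation is
$$\partial_tS=h^{-2}\,S\times\operatorname{Re}G=\partial_xJ_h(S),\tag{2.8}$$
where the second equality follows from (2.7).

**Theorem 2.3.** *Let $0<h,h'\le1$.*

- *Equation (2.8) defines a smooth global flow $\Phi^h_t$ on $X$, which conserves $|S(x)|$ for every $x$.*
- *The flows $\Phi^h$ and $\Phi^{h'}$ commute.*
- *The measure $\nu$ is invariant under $\Phi_t^h$.*

*Proof.* For fixed $h$, the map $S\mapsto G$ is smooth from $X$ to $C^1$, and it is bounded on bounded sets together with its derivatives. The first point follows from the Cauchy–Lipschitz theorem and the conservation of $|S(x)|$. By Gronwall's lemma, $D\Phi_t^h$ is bounded on $B$, locally uniformly in $t$.

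For a functional $F$, set $V_F=\nabla F\times S$, and let
$$\{F_1,F_2\}=DF_1[V_{F_2}]=\langle S,\nabla F_1\times\nabla F_2\rangle .$$
The symmetry of second derivatives and the Jacobi identity in $\mathbb R^3$ give
$$DV_{F_1}[V_{F_2}]-DV_{F_2}[V_{F_1}]=\nabla\{F_1,F_2\}\times S.\tag{2.9}$$
The vector field of (1.1) is $V_E$. That of (2.8) is $V_{H_h}$, since
$$\Omega:=\nabla H_h=-h^{-2}\operatorname{Re}G,\qquad\Omega_x=h^{-2}\,S\times J_h.\tag{2.10}$$

If $m_x=i\lambda S\times m$ and $m'_x=i\lambda'S\times m'$, then
$$(m\cdot m')_x=i(\lambda-\lambda')\,S\cdot(m\times m').$$
Integrate over $\mathbb T_L$, with $\lambda,\lambda'\in\{\pm1/h,\pm1/h'\}$. This shows that $\Delta_h$, $\Delta_{h'}$ and their conjugates Poisson commute. Hence $\{H_h,H_{h'}\}=0$, and the second point follows from (2.9).

For the last point, we first compute $\{H_h,E\}=-\langle\Omega_x,S\times S_x\rangle$ for smooth $S\in X$. We have
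$$(S\times J_h)\cdot(S\times S_x)=|S|^2J_h\cdot S_x-\tfrac12(|S|^2)_x\,J_h\cdot S,$$
and $(J_h\cdot S)_x=J_h\cdot S_x$ by (2.8). An integration by parts yields
$$\{H_h,E\}=\frac3{2h^2}\int\big(1-|S|^2\big)\,J_h\cdot S_x\,dx.\tag{2.11}$$

Let $f$ be a smooth function of finitely many Fourier coefficients, and let $F=f\circ\Phi^h_t$. Since
$$\frac d{dt}\int f\circ\Phi_t^h\,d\nu=\int DF[\Omega\times S]\,d\nu,$$
it suffices to show that the last integral vanishes.

Let $(e_k)$ be the real trigonometric orthonormal basis of $L^2(\mathbb T_L;\mathbb R^3)$. Then $\Pi_\varepsilon e_k=\chi_ke_k$, where $(\chi_k)$ decays rapidly. With $U=\Pi_\varepsilon S$, write $\Pi_\varepsilon\Omega(U)=\sum c_k(S)e_k$. We have
$$\sum_kDc_k[e_k\times S]=\sum_{k,l}\chi_k\chi_l\,D^2H_h(U)[e_k,e_l]\,\langle e_l,e_k\times S\rangle=0,$$
because the series converges absolutely and its terms are antisymmetric in $(k,l)$. Apply Lemma 2.2 to $Fc_k$ and $e_k$, and sum over $k$:
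$$\int DF[\Pi_\varepsilon\Omega(U)\times S]\,d\nu=\beta\int F\,\Big(-\{H_h,E\}(U)+\langle\partial_x\Omega(U),r_\varepsilon\rangle\Big)d\nu .$$
By (2.10), (2.11) and the embedding $C^\alpha\subset H^{1/4}$, the expression in parentheses is
$$O\big(\delta(U)+\|S\|_{C^\alpha}\|r_\varepsilon\|_{H^{-1/4}}\big).$$
It tends to zero in $L^1(\nu)$ as $\varepsilon\to0$, by (2.2), (2.5) and Lemma 2.1. The left hand side tends to $\int DF[\Omega\times S]\,d\nu$ by dominated convergence. ∎

## 3. Convergence at fixed time

The source term created by the saturation is $\partial_x(J-J_h)$. We show that it is small at equilibrium.

**Proposition 3.1.** *For every $\gamma<1/2$, we have $\|J_h-J\|_{L^1(\nu;H^{-1})}\lesssim h^\gamma$.*

The proof rests on a deterministic comparison of (2.8) with (2.6). For $S\in\Sigma$, set
$$\eta_h(S)=\sup_{x,y\in\mathbb R}\frac{|S(x)-S(y)|}{1+|x-y|/h},\qquad A=(1-h^2\partial_x^2)^{-1}S=\frac{e^{-|\cdot|/h}}{2h}*S .$$
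Since $\eta_h(S)\le h^\alpha\|S\|_{C^\alpha}$, (2.2) gives, uniformly in $L$,
$$\nu(\eta_h>\lambda)\lesssim L\exp(-c\lambda^2h^{-2\alpha}).\tag{3.1}$$

**Lemma 3.2.** *There exist $\eta_0,h_0>0$ such that the following holds if $h\le h_0$ and $\eta=\eta_h(S)\le\eta_0$. All constants are independent of $L$.*

1. *The equation $ha_x=S-(S\cdot a)a$ has solutions $a^\pm\in\Sigma$ with $a^\pm=\pm S+O(\eta)$.*
2. *We have $G=\theta g$, where $\theta\in\mathbb C$, $|\theta|\le2$ and $g=S+O(\eta)$. The vector $g(x)$ is a fixed function of $(a^+(x),a^-(x))$, smooth off the diagonal. If $\eta\le h^{1/3}$, then $|\theta-1|\lesssim e^{-L/\sqrt h}$.*
3. *We have $\operatorname{Re}g=A+O(\eta^2)$ and $\|h^{-1}\operatorname{Im}g-A\times A_x\|_*\lesssim\eta^2+\eta^3/h$.*

*Proof.* 1. The unit vector $n=A/|A|$ satisfies $|n-S|+h|n_x|\lesssim\eta$. If $a$ is a solution with values in $\mathbb S^2$, then $d=\frac12|a-n|^2$ satisfies
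$$hd_x=(a-n)\cdot\big(n-(n\cdot a)a+O(\eta)\big)\le-d(2-d)+C\eta\sqrt d .$$
The period map therefore sends the cap $\{\sqrt d\le2C\eta\}$ into itself, and Brouwer's theorem gives $a^+$. Replacing $S(x)$ with $-S(-x)$ gives $a^-$.

2\. Let $\psi\ne0$ solve $2h\psi_x=\hat S\psi$. Identify the line $\mathbb C\psi$ with the unit vector $a=(\psi^*\sigma_j\psi/|\psi|^2)_j$. A direct computation gives
$$ha_x=S-(S\cdot a)a,\qquad2h\,\partial_x\log|\psi|=S\cdot a .$$
Thus $a^\pm(x)$ are the eigenlines of $M(x)$. Since $\det M=1$, the eigenvalues are $\mu^{\pm1}$, with
$$\log|\mu|=\frac1{2h}\int_0^LS\cdot a^+\ge\frac L{2h}(1-C\eta^2).$$

Let $\hat g(x)$ be the matrix equal to $\pm1$ on the line $a^\pm(x)$. Then $g\cdot g=1$, $\Delta=\mu+\mu^{-1}$ and $m=(\mu-\mu^{-1})g$. The eigenlines of $\hat S$ are $\pm S$, so $g=S+O(\eta)$. Finally,
$$\theta=\frac{|\Delta|^2}{|\Delta|^2+\Lambda^2}\cdot\frac{1-\mu^{-2}}{1+\mu^{-2}},\qquad\frac{\Lambda^2}{|\Delta|^2}\le4\exp\Big(-\frac{2L}{\sqrt h}+\frac{CL\eta^2}h\Big),$$
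and the claims on $\theta$ follow.

3\. Fix $x_0$, and set $e=S(x_0)$, $\tilde S=S-e$, $\tilde g=g-e$ and $w=1+|x-x_0|/h$. Both $\tilde S$ and $\tilde g$ are $O(\eta w)$. Since $S\cdot S=g\cdot g=1$, both $e\cdot\tilde S$ and $e\cdot\tilde g$ are $O(\eta^2w^2)$.

Let $\Gamma=ie\times$, so that $\Gamma^2$ is the projection onto $e^\perp$. By (2.7),
$$(h\partial_x-\Gamma)\tilde g=-\Gamma\tilde S+i\tilde S\times\tilde g .$$
Applying $h\partial_x+\Gamma$, we obtain
$$(1-h^2\partial_x^2)\tilde g=\tilde S+h\Gamma\tilde S_x+f_0+h\partial_xf_1,\qquad f_0,f_1=O(\eta^2w^2).$$
Invert $1-h^2\partial_x^2$ and evaluate at $x_0$. This gives $g=A+ihS\times A_x+O(\eta^2)$.

Write $g=u+iv$. Then $u\cdot v=0$, $v=O(\eta)$, $u\cdot S=1+O(\eta^2)$ and $hu_x=-S\times v$. Therefore
$$h\,u\times u_x=(u\cdot S)\,v=v+O(\eta^3).$$
We conclude by (1.2), since $u-A=O(\eta^2)$ and $|u_x|+|A_x|\lesssim\eta/h$. ∎

*Proof of Proposition 3.1.* We may assume that $h$ is small. On $\Sigma$ we have $|m|\lesssim e^{L/2h}$, hence $|J_h|\lesssim h^{-1}e^{L/\sqrt h}$. Since $2\alpha>1/2$, (3.1) shows that the event $\{\eta_h>\eta_0\}$ contributes $O(h)$.

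On the event $\{h^{1/3}<\eta_h\le\eta_0\}$, we have $|J_h|\lesssim h^{-1}$. This event also contributes $O(h)$, because $\alpha>1/3$. On both events, the contribution of $J$ is bounded by the Cauchy–Schwarz inequality.

On the remaining event, Lemma 3.2 gives
$$\|J_h-A\times A_x\|_{H^{-1}}\lesssim h^{3\alpha-1}\|S\|^3_{C^\alpha}.$$
Multiply the kernel of $A$ by a fixed even cut-off supported in $[-1/8,1/8]$, and normalize it. This changes $A$ by $O(e^{-c/h})$ in $C^1$. Lemma 2.1 then gives $\|A\times A_x-J\|_{L^2(\nu;H^{-1})}\lesssim h^{1/2}$. It remains to take $\alpha$ close to $1/2$. ∎

In [6], a bound on the source term is combined with a stability estimate which is uniform in $h$. No such estimate is available at Brownian regularity. In the next section, commutation replaces it.

## 4. Convergence using commuting flows

**Definition 4.1.** An *admissible solution* on an interval $I\ni0$ is a random element $S$ of $C(I\times\mathbb T_L;\mathbb S^2)$, on any probability space, with the following two properties. For some $C_0$, the law of $S(t)$ is at most $C_0\nu$ for all $t\in I$. Almost surely,
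$$S(t)=S(0)+\int_0^t\partial_xJ(S(s))\,ds\quad\text{in }H^{-2},\qquad t\in I.$$

We do not assume that $S$ is a function of $S(0)$. The main result is the following.

**Theorem 4.2.** *There is a measurable map $S_0\mapsto(\Phi_tS_0)_{t\in\mathbb R}$ from $\Sigma$ to $C(\mathbb R\times\mathbb T_L;\mathbb S^2)$ with the following properties.*

1. *Each $\Phi_t$ preserves $\nu$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere. If $S_0$ has law $\nu$, then $\Phi_tS_0$ is an admissible solution on $\mathbb R$ with datum $S_0$. It is locally Hölder continuous of any order less than $1/4$ in $t$ and less than $1/2$ in $x$.*
2. *Every admissible solution satisfies, for all $\gamma<1/2$,*
$$\mathbb E\,\|S(t)-\Phi^h_tS(0)\|_{H^{-2}}\lesssim C_0\,|t|\,h^\gamma,\qquad t\in I.\tag{4.1}$$
*In particular, almost surely, $S(t)=\Phi_tS(0)$ for all $t\in I$.*

**Remark 4.3.** No renormalization is involved. By Lemma 2.1 and the Borel–Cantelli lemma, for almost every $S_0$, the distribution $\partial_tS$ is the limit of $\Pi_\varepsilon S\times\partial_x^2\Pi_\varepsilon S$ along $\varepsilon=2^{-j}$.

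The proof uses the next lemma. Its last point says that $\Phi^h$ almost commutes with (1.1) on smooth maps whose length is close to one.

**Lemma 4.4.** *Fix $h$, $T>0$ and $\phi\in C^\infty(\mathbb T_L;\mathbb R^3)$, on which the constants may depend. Let $U\in B$ and $|t|\le T$.*

1. *We have $\Phi^h_tU=R_t(U)U$, where $R_t$ is continuous from $B$ to $C^1(\mathbb T_L;SO(3))$, with $\|R_t(U)\|_{C^1}\lesssim1$. If $U$ is smooth, so is $\Phi_t^hU$.*
2. *The gradient $\zeta$ of $U\mapsto\langle\phi,\Phi_t^hU\rangle$ satisfies $\|\zeta\|_{C^1}\lesssim1$ and $\|\zeta_x\|_{C^\alpha}\lesssim1+\|U\|_{C^\alpha}$.*
3. *If $U$ is smooth, then $\big|\langle\zeta,V_E(U)\rangle-\langle\phi,V_E(\Phi_t^hU)\rangle\big|\lesssim\delta(U)$.*

*Proof.* Let $Z(s)=\Phi_s^hU$. Define $R_s$ by $\partial_sR_s=\Omega(Z(s))\times R_s$ and $R_0=\mathrm{Id}$. The map $\Omega$ is smooth from $X$ to $C^1$, and by (2.7) it sends $C^k$ to $C^{k+1}$. This gives the first point.

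The linearized equation is $\partial_sw=\Omega\times w+D\Omega[w]\times Z$. Since $D\Omega$ is symmetric, we have $\zeta=\zeta(0)$, where $\zeta(s)$ solves the adjoint equation
$$\partial_s\zeta=\Omega\times\zeta+D\Omega[\zeta\times Z],\qquad\zeta(t)=\phi .$$
We have $\|\Omega\|_{C^1}\lesssim1$ and $\|D\Omega[v]\|_{C^1}\lesssim\|v\|_\infty$. By (2.10), we also have
$$\|\Omega_x\|_{C^\alpha}\lesssim\|Z\|_{C^\alpha},\qquad\|\partial_xD\Omega[v]\|_{C^\alpha}\lesssim\|v\|_{C^\alpha}+\|Z\|_{C^\alpha}\|v\|_\infty .$$
Moreover, $\|Z\|_{C^\alpha}\lesssim\|U\|_{C^\alpha}$ by the first point. Gronwall's lemma, first in $C^1$ and then in $C^{1,\alpha}$, gives the second point.

Finally, (2.9) yields
$$\frac d{ds}\langle\zeta(s),V_E(Z(s))\rangle=\big\langle\zeta,DV_E[V_{H_h}]-DV_{H_h}[V_E]\big\rangle=D\{H_h,E\}(Z)[v],$$
where $v=\zeta\times Z$. Since $v\cdot Z=0$, the factor $1-|Z|^2$ in (2.11) has zero derivative in the direction $v$. The right hand side therefore equals
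$$\frac3{2h^2}\int(1-|Z|^2)\big(DJ_h[v]\cdot Z_x+J_h\cdot v_x\big)\,dx .$$
This is $O(\delta(U))$, because $|Z|=|U|$ and $\|Z_x\|_\infty+\|v_x\|_\infty\lesssim1+\|U_x\|_\infty$. Integrating in $s$ gives the third point. ∎

*Proof of Theorem 4.2. Existence.* Since the saturated flows commute,
$$\Phi_t^hS_0-\Phi_t^{h'}S_0=\int_0^t\partial_x(J_h-J_{h'})\big(\Phi_s^h\Phi_{t-s}^{h'}S_0\big)\,ds.\tag{4.2}$$
They preserve $\nu$, so Proposition 3.1 shows that $(\Phi_t^h)_h$ is Cauchy in $L^1(\nu;H^{-2})$ as $h\to0$. Bounded sets of $C^\alpha$ are relatively compact in $X$. In view of (2.2), $\Phi_t^h$ thus converges in probability in $\Sigma$. Its limit $\Phi_t$ preserves $\nu$.

For every $\nu$-integrable $f$, scalar or Hilbert-valued, we have $f\circ\Phi_t^h\to f\circ\Phi_t$ in $L^1(\nu)$. Indeed, this holds for bounded continuous $f$, and composition is an isometry. Taking $f=\Phi_s$ gives the group law. Taking $f=J$ and using Proposition 3.1, we may pass to the limit in (2.8):
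$$\Phi_tS_0=S_0+\int_0^t\partial_xJ(\Phi_sS_0)\,ds\quad\text{in }L^1(\nu;H^{-2}).$$

Write $S(t)=\Phi_tS_0$, and test this equation against the kernel of $\Pi_\varepsilon$. By (2.2) and (2.4),
$$\|S(t,x)-S(s,x)\|_{L^q(\nu)}\lesssim\varepsilon^{1/2}+|t-s|\,\varepsilon^{-3/2}.\tag{4.3}$$
For $|t-s|\le1$, the choice $\varepsilon=|t-s|^{1/2}$ gives the bound $|t-s|^{1/4}$. Together with (2.2), Kolmogorov's criterion provides a version with the stated regularity.

*Uniqueness.* Let $S$ be an admissible solution. Fix $h$, $t$ and a smooth $\phi$. The function $U(s)=\Pi_\varepsilon S(s)$ is absolutely continuous with values in $X$, and
$$\partial_sU=V_E(U)+\partial_xr_\varepsilon(S(s)).$$
Set $Z_\varepsilon(s)=\Phi^h_{t-s}U(s)$ and $Z(s)=\Phi_{t-s}^hS(s)$. The chain rule and Lemma 4.4 give
$$\frac d{ds}\langle\phi,Z_\varepsilon\rangle=\big\langle\phi_x,J_h(Z_\varepsilon)-Z_\varepsilon\times\partial_xZ_\varepsilon\big\rangle+O\big(\delta(U)+\|S(s)\|_{C^\alpha}\|r_\varepsilon(S(s))\|_{H^{-1/4}}\big).\tag{4.4}$$

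We let $\varepsilon\to0$ with $h$ fixed. The law of $S(s)$ is at most $C_0\nu$. By (2.5) and Lemma 2.1, the error term therefore tends to zero in $L^1(ds\,d\mathbb P)$. Also, $J_h(Z_\varepsilon)\to J_h(Z)$ boundedly.

For the remaining term, set $R^\varepsilon=R_{t-s}(U(s))$ and $R=R_{t-s}(S(s))$. Then $R^\varepsilon\to R$ boundedly in $C^1$. By Lemma 2.1,
$$Z_\varepsilon\times\partial_xZ_\varepsilon=R^\varepsilon(U\times U_x)+R^\varepsilon U\times R^\varepsilon_xU\longrightarrow RJ(S)+RS\times R_xS\tag{4.5}$$
in $L^1(ds\,d\mathbb P;H^{-1})$.

We claim that this limit is $J(Z)$. By the same computation, it is the limit of $RU\times\partial_x(RU)$. Since $Z=RS$, we have $\|\Pi_\varepsilon Z-RU\|_\infty\lesssim\varepsilon$. The derivatives of $\Pi_\varepsilon Z$ and $RU$ are $O(\varepsilon^{\alpha-1}\|S\|_{C^\alpha})$. By (1.2), the limit in (4.5) is thus also the limit of $\Pi_\varepsilon Z\times\partial_x\Pi_\varepsilon Z$. By Theorem 2.3, the law of $Z(s)$ is at most $C_0\nu$, so the claim follows from Lemma 2.1.

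Integrate (4.4) over $[0,t]$, and let $\phi$ range over a countable dense set. Almost surely,
$$S(t)-\Phi_t^hS(0)=\int_0^t\partial_x(J-J_h)(Z(s))\,ds .$$
The $h$-dependent constants of Lemma 4.4 have disappeared from this identity, and Proposition 3.1 gives (4.1). Letting $h\to0$, we obtain $S(t)=\Phi_tS(0)$ almost surely for each $t$. By continuity, this holds for all $t$ simultaneously. ∎

## 5. Convergence in large volume

Let $\nu_\infty$ be the law of the stationary Brownian motion indexed by $\mathbb R$. We define $J$ by (2.3) for compactly supported $\phi$.

Let $S_0$ have law $\nu_\infty$. We obtain a loop $S_0^L$ of length $L$ by closing its restriction to $[-L/4,L/4]$ with a Brownian bridge of length $L/2$, conditionally independent of $S_0$ given the endpoints. Since $p_{L/2}\to1/4\pi$ uniformly, the density of the law of $S_0^L$ with respect to $\nu_L$ tends to one uniformly. We now display the length in the notation for the flows.

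**Theorem 5.1.** *For every $t$, $\Phi^L_tS_0^L$ converges in probability as $L\to\infty$, locally uniformly in $x$. The limit $\Phi^\infty_tS_0$ depends only on $S_0$. The maps $\Phi_t^\infty$ preserve $\nu_\infty$ and satisfy the group law almost everywhere. The process $\Phi_t^\infty S_0$ has a continuous version, which almost surely solves $\partial_tS=\partial_xJ(S)$ in $\mathcal D'(\mathbb R^2)$.*

*Proof.* Fix $t$ and $\phi\in C_c^\infty(\mathbb R)$. All constants are now independent of $L$ and $h$.

*Step 1: the saturation error is locally uniform in $L$.* Let $h\le L^{-1/3}$ be small. For a datum of law $\nu_L$, let $Z(s)$, $s\in[0,t]$, be its image under either $\Phi_s^{h,L}$ or $\Phi_s^{h,L}\Phi_{t-s}^{h/2,L}$. We claim that, outside an event of probability $O(h)$,
$$\eta_h(Z(s))\le\tfrac12h^{1/3}\quad\text{for all }s\in[0,t].\tag{5.1}$$
Indeed, by invariance and (3.1), we may assume that $\eta_h(Z(s))\le\frac14h^{1/3}$ at all multiples of $h^3$ in $[0,t]$. As long as $\eta_h(Z)\le\eta_0$, Lemma 3.2 gives $\|\partial_sZ\|_\infty\lesssim h^{-2}$; note that $\eta_{h/2}\le\eta_h$. Since $\eta_h$ is 2-Lipschitz for the uniform norm, (5.1) follows by continuity.

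When (5.1) holds, Lemma 3.2 gives
$$|\langle\phi_x,J_h-J\rangle|\lesssim h+\eta_h^2+\eta_h^3/h+|\langle\phi_x,A\times A_x-J\rangle|$$
at $Z(s)$, and the same holds with $h/2$. By (2.2), $\mathbb E\,\eta_h^3\lesssim h^{3\alpha}(\log2L)^{3/2}$. The last term is $O(h^{1/2})$ in $L^2(\nu_L)$, by the last assertion of Lemma 2.1, with the kernel truncated as in Section 3.

Insert these bounds into (4.2) with $h'=h/2$. On the exceptional event, use $|S|=1$. Summing over $h,h/2,h/4,\dots$, we find $\gamma>0$ such that
$$\int\big|\langle\phi,\Phi_t^LS-\Phi_t^{h,L}S\rangle\big|\,d\nu_L\lesssim h^\gamma.\tag{5.2}$$

*Step 2: the saturated flow is local.* Let $L\le L'\le2L$ and $h=(2L)^{-1/3}$. Set $S(s)=\Phi_s^{h,L}S_0^L$ and $\tilde S(s)=\Phi_s^{h,L'}S_0^{L'}$. Outside an event of probability $O(h)$, both satisfy (5.1).

Let $a,\tilde a$ be the corresponding solutions $a^+$ of Lemma 3.2, and let $b=a-\tilde a$. Since $b\cdot a=-b\cdot\tilde a=|b|^2/2$,
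$$\frac h2\partial_x|b|^2\le-\frac12S\cdot(a+\tilde a)|b|^2+|S-\tilde S||b|\le-\frac12|b|^2+2|S-\tilde S||b| .$$
Hence
$$|b(x)|\lesssim h^{-1}\int_{-\infty}^xe^{-(x-y)/2h}|S-\tilde S|(y)\,dy .$$
A symmetric bound holds for $a^-$.

Set $Q(s)=\sup_xe^{-|x|}|S-\tilde S|(s,x)$. By the second point of Lemma 3.2, $e^{-|x|}|G-\tilde G|\lesssim Q+e^{-L}$. Since $Q(0)\le2e^{-L/4}$, equation (2.8) and Gronwall's lemma give
$$Q(t)\lesssim\exp\big(C|t|L^{2/3}-L/4\big).$$

*Step 3: the limit.* Combining this with (5.2), we get
$$\mathbb E\,\big|\langle\phi,\Phi_t^LS_0^L-\Phi_t^{L'}S_0^{L'}\rangle\big|\lesssim L^{-\gamma/3},\qquad L\le L'\le2L .$$
This is summable over dyadic $L$. With the local Hölder bounds, it yields the stated convergence.

The same estimate holds with $L'=L$ and two independent choices of the bridge. The two resulting limits are equal, and conditionally independent given $S_0$. They are therefore a function of $S_0$.

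The limit has law $\nu_\infty$, because $\nu_L\to\nu_\infty$ locally. By the stationarity of the periodic flows, the pair $(\Phi_s^\infty S_0,\Phi_{s+t}^\infty S_0)$ has the same law as $(S_0,\Phi_t^\infty S_0)$. This is the group law.

Finally, Lemma 2.1 approximates $\langle\phi_x,J\rangle$ in $L^2$, uniformly in $L\le\infty$, by bounded functionals which are continuous for locally uniform convergence. Hence the equation passes to the limit. The continuous version is obtained from (4.3), as before. ∎

## Appendix A. Saturation by a lattice

High frequencies can also be removed by discretizing space. Take $L=1$, and consider the classical Heisenberg chain
$$\dot S_j=N^2\,S_j\times(S_{j+1}+S_{j-1}),\qquad j\in\mathbb Z/N\mathbb Z.\tag{A.1}$$
By Liouville's theorem, it preserves the probability measure $\mu_N$ proportional to $\exp(\beta N\sum_jS_j\cdot S_{j+1})\prod_j dS_j$. For finite energy data, its continuum limit goes back to [18]. No commuting flows are needed for (A.1), since the uniqueness in Theorem 4.2 is enough.

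**Theorem A.1.** *Let $S^N(t,x)$ be the piecewise affine interpolation of the solution to (A.1) with initial law $\mu_N$. Then $S^N$ converges in law, in $C(\mathbb R\times\mathbb T_1;\mathbb R^3)$, to $\Phi_tS_0$, where $S_0$ has law $\nu$.*

*Proof.* Let $k$ be the Markov kernel on $\mathbb S^2$ proportional to $e^{b\,a\cdot a'}$, where $b=\beta N$. Its eigenvalue on the spherical harmonics of degree $\ell$ is the ratio of modified Bessel functions $\lambda_\ell=I_{\ell+1/2}(b)/I_{1/2}(b)$. These numbers are positive and decreasing, and
$$\lambda_0=1,\qquad\lambda_1=\coth b-\frac1b,\qquad\lambda_{\ell-1}-\lambda_{\ell+1}=\frac{2\ell+1}b\lambda_\ell .$$
It follows that
$$\lambda_\ell=1-\frac{\ell(\ell+1)}{2b}+O_\ell(b^{-2}),\qquad\lambda_{\ell+1}\le\Big(1+\frac{2\ell+1}b\Big)^{-1}.$$
If $n/N\to x>0$, then $\lambda_\ell^n\to e^{-x\ell(\ell+1)/2\beta}$ and $\lambda_\ell^n\lesssim(1+\ell)^{-4}$. Thus the kernel of $k^n$ converges uniformly to $p_x$.

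This has two consequences. The finite-dimensional marginals of $\mu_N$ converge to those of $\nu$. On a half circle, $\mu_N$ has a uniformly bounded density with respect to the stationary Markov chain with kernel $k$.

For this Markov chain, the increment $S_{j+1}-S_j$ has conditional mean $O(1/N)$ and conditional $q$-th moment $O(N^{-q/2})$. Burkholder's inequality gives the discrete analogue of (2.1). Under $\mu_N$, we infer
$$\|S_i-S_j\|_{L^q}\lesssim\Big(\frac{|i-j|}N\Big)^{1/2},\qquad\Big\|\sum_j\psi_j\cdot(S_j\times S_{j+1})\Big\|_{L^q}\lesssim\Big(\frac1N\sum_j|\psi_j|^2\Big)^{1/2}.$$
Moreover, (A.1) implies
$$\frac d{dt}\,\frac1N\sum_j\phi_j\cdot S_j=-\sum_jN(\phi_{j+1}-\phi_j)\cdot\big(S_j\times(S_{j+1}-S_j)\big).\tag{A.2}$$
Take for $\phi$ a bump of width $|t-s|^{1/2}$, or a single site if $|t-s|\le N^{-2}$. As in (4.3), we get $\|S_j(t)-S_j(s)\|_{L^q}\lesssim|t-s|^{1/4}$. The sequence $(S^N)$ is therefore tight, and every limit point $S$ has law $\nu$ at each time.

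Now let $\phi$ be smooth and $\phi_j=\phi(j/N)$. Cut the circle into $n$ equal arcs. On each arc, replace $N(\phi_{j+1}-\phi_j)$ and the first factor $S_j$ in (A.2) by their values at the left endpoint. By the discrete analogue of (2.1), the error is $O(n^{-1/2})$ in $L^2$. Up to $o(1)$ as $N\to\infty$, the sum becomes the Riemann sum $\mathcal R_n$ of (2.3) for $\phi_x$, which is bounded and continuous on $B$. Hence
$$\mathbb E\,\Big|\langle\phi,S(t)-S(0)\rangle+\int_0^t\mathcal R_n(S(s))\,ds\Big|\lesssim|t|\,n^{-1/2}.$$
Letting $n\to\infty$ shows that $S$ is an admissible solution. By Theorem 4.2, $S(t)=\Phi_tS(0)$. All limit points thus have the same law, and the whole sequence converges. ∎
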